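\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{ex}{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Leg}{\mathrm{Leg}}
\newcommand{\FLeg}{\mathrm{FLeg}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wo}{\texttt{(}}
\newcommand{\wc}{\texttt{)}}

\title{Loops of Legendrian Unknots and Unlinks in Tight 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a one-parameter version of the Eliashberg--Fraser theorem. In any tight contact 3-manifold, a loop of Legendrian unlinks, with arbitrary Thurston--Bennequin and rotation numbers, is contractible if and only if it is formally contractible. The same holds for transverse unlinks. We compute the fundamental group of (1) the space of Legendrian unknots in the standard $S^3$ and (2) the space of Legendrian unlinks in the standard $\R^3$, for all values of the classical invariants. To do this, we encode loops of spanning discs in a groupoid of chord diagrams, and show that its vertex group is generated by one bypass triangle.
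\end{abstract}

\section{Introduction}

The topology of spaces of Legendrian links has attracted growing attention. K\'alm\'an \cite{Ka} found loops of Legendrian knots which are contractible as smooth loops but not as Legendrian loops. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP1} showed that these loops are already nontrivial for formal reasons, which raises the question of when formal data classify Legendrian loops. In \cite{FMP2} they proved that the space of Legendrian unknots with $tb=-1$ in the standard $S^3$ is homotopy equivalent to $U(2)$. Fern\'andez and Min \cite{FM} treated cables with maximal Thurston--Bennequin number. More recently, Corrigan and Nonino \cite{CN} began the study of Legendrian motion groups, and Mart\'inez-Aguinaga \cite{MA} studied smooth families of knots which cannot be made Legendrian.

For individual knots, the basic classification theorem is that of Eliashberg and Fraser \cite{EF}: Legendrian unknots in a tight manifold are determined by $tb$ and $rot$. As far as we know, its analogue for loops was known only for $tb=-1$. That case is special, because a convex spanning disc then has only one possible dividing set. When $tb=-n$, the number of dividing sets can be exponential in $n$, and a loop of discs can travel among all of them. The goal of this paper is to settle the problem for all unknots, and for all unlinks.

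Let $\Leg(M)$ be the space of Legendrian links in a contact 3-manifold $(M,\xi)$. A {\it formal Legendrian link} is a smooth link $\gamma$ together with a homotopy $F_\tau$ of nowhere-zero vector fields along $\gamma$, with $F_0=\gamma'$ and $F_1$ tangent to $\xi$. These form a space $\FLeg(M)$, which contains $\Leg(M)$. An {\it unlink} is a link whose components bound disjoint discs.

\begin{rem}
Links are parametrized and their components are ordered. Contact structures are positive and co-oriented, and ambient manifolds are connected and have no boundary. All families are smooth.
\end{rem}

\begin{thm}\label{main.thm}
Let $L$ be a Legendrian unlink in a tight contact 3-manifold $(M,\xi)$. Then
$$\pi_1(\Leg(M),L)\longrightarrow\pi_1(\FLeg(M),L)$$
is injective.
\end{thm}

The proof also computes these groups. Call a Legendrian unknot {\it mixed} if $tb+|rot|\leq -3$. By \cite{EF}, this means that it has been stabilized with both signs. Let $P\Sigma_m$ be the group of automorphisms of the free group on $x_1,\dots,x_m$ which send each $x_i$ to a conjugate of itself.

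\begin{thm}\label{groups.thm}
\leavevmode
\begin{enumerate}
\item If $L$ is a Legendrian unknot in the standard $S^3$, then $\pi_1(\Leg(S^3),L)$ is $\Z^2$ if $L$ is mixed, and $\Z$ otherwise.
\item If $L$ is an $m$-component Legendrian unlink in the standard $\R^3$ with exactly $k$ mixed components, then $\pi_1(\Leg(\R^3),L)\cong P\Sigma_m\times\Z^{2m+k}$.
\end{enumerate}
\end{thm}

Formal transverse links are defined in the same way as formal Legendrian links, with $F_1$ positively transverse to $\xi$.

\begin{cor}\label{transverse.cor}
In a tight contact 3-manifold, every formally contractible loop of transverse unlinks is contractible.
\end{cor}

We cut a loop of spanning discs into bypass attachments, following the discretization method of Colin \cite{Co} and Honda \cite{H2}. The resulting combinatorics is that of the contact category of the disc, studied by Mathews \cite{Ma} and Honda--Tian \cite{HT}. Chord diagrams, stackability, bypass triangles and the local relations among bypasses all come from that theory. The new step is Proposition~\ref{cyclic.prop}: once the bypasses are inverted, a single triangle generates every loop. A theorem of Huang \cite{Hu} then shows that this generator is detected by a Hopf invariant. We make no claim about higher homotopy groups.

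\section{Background on convex discs}\label{background.sec}

Let $D$ be the closed unit disc. Near $\partial D$ we use the angle $\theta$ and the coordinate $x=1-r$. Near $\partial D\times\R$ in $\R^2\times\R$, consider the contact form
$$\alpha_n=\cos(n\theta)\,dx-\sin(n\theta)\,dt .$$
A Legendrian unknot in a tight manifold has $tb=-n\le -1$ \cite{E1}. By the Legendrian neighborhood theorem, it bounds a disc whose collar is modeled on $D\times\{0\}$ in this chart.

A {\it diagram} is an isotopy class of $n$ disjoint chords in $D$ joining the $2n$ points where $\sin n\theta=0$. Its regions are signed by the sign of $\alpha_n(\partial_t)$ along $\partial D$. It has {\it type} $(p,q)$ if there are $p+1$ positive and $q+1$ negative regions, so that $p+q+1=n$. For each diagram $\Gamma$, fix a $t$-invariant contact structure $\xi_\Gamma$ near $D\times\R$ which has dividing set $\Gamma$ and equals $\ker\alpha_n$ near $\partial D\times\R$. It is tight by Giroux's criterion.

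\begin{defn}
An {\it admissible disc} in $(M,\xi)$ is a germ along $D\times\{0\}$ of an orientation-preserving embedding $\varphi$ into $M$, with $\varphi^*\xi=\ker\alpha_n$ near $\partial D\times\{0\}$. It is {\it standard}, with diagram $\Gamma$, if $\varphi^*\xi=\xi_\Gamma$.
\end{defn}

The boundary of a standard disc has $tb=-n$ and $|rot|=|p-q|$, and its classical invariants determine $(p,q)$. It is mixed exactly when $pq>0$.

\begin{defn}
A {\it slab} from $\Gamma$ to $\Gamma'$ is a contact structure near $D\times[a,b]$ which equals $\ker\alpha_n$ near the side, $\xi_\Gamma$ near the bottom, and $\xi_{\Gamma'}$ near the top. Slabs can be stacked. We allow ourselves to lengthen a slab by adding a $t$-invariant piece.
\end{defn}

\subsection{Bypasses}
The chords of a diagram are the edges of its dual tree. An {\it arc} of the diagram is a path of three edges in this tree. Number the six endpoints of these chords in cyclic order. They are joined in one of the three patterns
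\begin{equation}\label{triangle.eq}
\{12,36,45\},\qquad \{14,23,56\},\qquad \{16,25,34\}.
\end{equation}
Keeping the other chords fixed, we obtain three diagrams of the same type. Attaching a bypass along the arc permutes them cyclically. We call each of the three steps an {\it edge}, and the resulting loop a {\it triangle}. Each edge is realized by a {\it bypass slab}.

Label the $2n$ boundary points cyclically, in the direction for which rounding the corners of a slab joins the point $j$ on the bottom to the point $j-1$ on the top. The pair $(\Gamma,\Gamma')$ is {\it stackable} if joining $\Gamma$ to $\Gamma'$ in this way gives one circle. The two ends of an edge form a stackable pair. A directed path of edges $\Gamma_0\to\dots\to\Gamma_l$ is {\it tight} if $(\Gamma_0,\Gamma_j)$ is stackable for every $j$.

We use the following known results.

\begin{enumerate}
\item[(C1)] An admissible disc in a tight manifold can be made standard by an ambient isotopy supported arbitrarily near the disc and away from its boundary. This is the genericity and flexibility of convex surfaces \cite{G1}, \cite[Section 3]{H1}.
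\item[(C2)] Two tight slabs from $\Gamma$ to $\Gamma'$ of the same length are isotopic relative to a neighborhood of the boundary \cite{E1}. Every tight contact structure on $\R^3$ is standard \cite{E2}.
\item[(C3)] A tight slab is isotopic, relative to its boundary, to a stack of bypass slabs \cite{G2}, \cite[Section 3]{H2}. Bypasses which do not meet three distinct chords may be omitted: they either create a closed dividing curve, which is impossible, or do not change the diagram.
\item[(C4)] The stack of bypass slabs along a tight path is tight. Indeed, each bypass is attached to a tight ball and leaves the dividing set of its boundary connected. It is therefore trivial, and trivial bypasses preserve tightness \cite[Section 2]{H2}.
\item[(C5)] The stack of three bypass slabs around a triangle differs from the $t$-invariant slab, as a plane field relative to the boundary, by a generator of $\pi_3(S^2)$ \cite{Hu}.
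\end{enumerate}

\subsection{Embeddings of balls}
Let $S\xi$ be the circle bundle of directions in $\xi$. For $m$ disjoint admissible discs or embedded slabs, let $\ev\in(S\xi)^m$ record the directions of the (bottom) boundary curves at $\theta=0$.

\begin{lem}\label{ball.lem}
Fix $m$ objects, each a tight slab or a disc with germ $\xi_\Gamma$. The space of germs of contact embeddings of their disjoint union in $(M,\xi)$ is nonempty and connected, and $\ev$ identifies its fundamental group with $\pi_1(S\xi)^m$.
\end{lem}

\begin{proof}
Each object has arbitrarily small neighborhoods which are tight open balls, hence standard by (C2). A compact family of germs is defined on one such neighborhood. So it suffices to treat embeddings of $m$ star-shaped balls in the standard $\R^3$. The contact Alexander trick, which conjugates by the contact dilations, deforms any compact family of these to a family determined by the images of the centers and of one direction in $\xi$ at each center; see \cite[Section 2.6]{Ge}. Requiring the centers to be distinct removes a subset of codimension three from $(S\xi)^m$, which changes neither $\pi_0$ nor $\pi_1$.
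\end{proof}

\section{A Groupoid of Chord Diagrams}\label{groupoid.sec}

\begin{defn}
Let $\cG_{p,q}$ be the groupoid whose objects are the diagrams of type $(p,q)$, generated by the edges, with the relations that any two tight paths with the same endpoints are equal. We compose from left to right.
\end{defn}

If $pq=0$, there is one diagram and there are no edges. In this section we find the vertex group when $pq>0$.

\subsection{Subdiagrams and sums}
An {\it ear} is a chord joining consecutive points. Suppose that $\Gamma$ and $\Gamma'$ both have an ear at $j,j+1$. After joining, these two ears form a zigzag from the point $j+2$ of $\Gamma$ to the point $j-1$ of $\Gamma'$. So deleting both ears does not affect stackability. In particular $(\Gamma,\Gamma)$ is always stackable.

Let $A$ be a set of chords of $\Gamma$ forming a connected subtree. Every other chord has both endpoints between two cyclically consecutive endpoints of $A$. We may therefore rejoin the endpoints of $A$ according to any diagram of the same type as $A$, leaving the other chords fixed. The fixed chords can be removed by deleting ears one at a time. Hence rejoining takes edges to edges and tight paths to tight paths. It defines a functor from the groupoid of $A$ to $\cG_{p,q}$, which we call a {\it subsystem}.

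Next suppose that $I=\{1,\dots,r\}$ is an interval of boundary points, and exactly one chord leaves $I$. Cutting this chord gives a diagram $\Gamma_1$ on $I\cup\{*\}$ and a diagram $\Gamma_2$ on the remaining points and $*$. We write $\Gamma=\Gamma_1\natural\Gamma_2$.

\begin{lem}\label{square.lem}
Given edges $\Gamma_1\to\Gamma_1'$ and $\Gamma_2\to\Gamma_2'$, the square of edges from $\Gamma_1\natural\Gamma_2$ to $\Gamma_1'\natural\Gamma_2'$ commutes in $\cG_{p,q}$.
\end{lem}

\begin{proof}
It suffices to show that a sum of stackable pairs is stackable, since both paths around the square are then tight. Write $b_j$ and $t_j$ for the bottom and top points. Take the circle formed by the first pair, and remove the connections $b_1t_*$ and $b_*t_r$. By planarity, the two remaining arcs join $b_*$ to $b_1$ and $t_*$ to $t_r$. Likewise the second pair gives arcs joining $b_*$ to $b_{r+1}$ and $t_*$ to $t_{2n}$. In the sum, the two points $b_*$ are identified, so are the two points $t_*$, and we add the connections $b_1t_{2n}$ and $b_{r+1}t_r$. The result is one circle.
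\end{proof}

\subsection{The triangle is central}

\begin{lem}\label{strip.lem}
Suppose $\min(p,q)=1$. Then all triangles based at a diagram $\Gamma$ are equal in $\cG_{p,q}$, and they generate the vertex group at $\Gamma$.
\end{lem}

\begin{proof}
For one of the two signs there are exactly two regions. Number the boundary segments of the other sign by $\Z/n$, in the direction of the labels. A diagram then consists of one band joining two of these segments $i$ and $j$, and ears cutting off the rest. Denote it by $\{i,j\}$. The triangles are the triples $\{i,j\},\{i,l\},\{j,l\}$.

Put $\{i,j\}$ on the bottom and $\{k,l\}$ on the top. The bottom band is attached to the top disc at the positions $i-\frac12$ and $j-\frac12$. The pair is stackable exactly when this band connects the two sides of the top band. Equivalently, the chords $[i-\frac12,j-\frac12]$ and $[k,l]$ cross.

The diagrams form the quotient of the strip
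$$S=\{(i,j)\in\Z^2: i<j<i+n\}$$
by the map $T(i,j)=(j,i+n)$. By the criterion above, the edges lift to the steps in $S$ which increase one coordinate. The pair $\big((i,j),(k,l)\big)$ is stackable whenever $i\le k<j\le l<i+n$. It follows that two successive steps in the same direction equal a single step, and that every unit square with its four corners in $S$ commutes.

Any two increasing paths of unit steps in $S$ with the same endpoints differ by such squares. So all increasing paths with the same endpoints are equal in $\cG_{p,q}$. Any finite subset of $S$ can be joined to a common point by increasing paths, so the same is true of arbitrary paths. Finally, every triangle lifts to a path from $(i,j)$ to $T(i,j)$, and every loop lifts to a path from $(i,j)$ to some $T^a(i,j)$.
\end{proof}

Call two arcs of $\Gamma$ {\it adjacent} if they share two chords. Together they form a subtree with four edges which is not a star. They therefore lie in a subsystem of type $(1,2)$ or $(2,1)$.

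\begin{lem}\label{central.lem}
For all $p,q>0$, the triangles based at $\Gamma$ define a single element $z_\Gamma$ of $\cG_{p,q}$. For every edge $e:\Gamma\to\Gamma'$ we have $z_\Gamma e=e z_{\Gamma'}$.
\end{lem}

\begin{proof}
Adjacent arcs define the same element, by Lemma~\ref{strip.lem} applied to their subsystem. Two arcs with the same middle edge are connected by adjacencies, since we can change their end edges one at a time. The possible middle edges are those which meet no leaf, and these form a connected subtree. If $f,g$ are consecutive edges of that subtree, extend them to a path $d,f,g,h$. Then $(d,f,g)$ and $(f,g,h)$ are adjacent. This proves the first claim. For the second, compute both sides using the triangle which contains $e$.
\end{proof}

\subsection{The triangle generates}

\begin{prop}\label{cyclic.prop}
The groupoid $\cG_{p,q}$ is connected. If $pq>0$, its vertex group at $\Gamma$ is generated by $z_\Gamma$.
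\end{prop}

\begin{proof}
Read a diagram from the point $1$ as a balanced word of parentheses. Order these words lexicographically, with $\wc<\wo$. The patterns in \eqref{triangle.eq} become
$$\texttt{()(())}\ <\ \texttt{(())()}\ <\ \texttt{((()))}.$$
Passing to a subsystem preserves this order, since the letters of the fixed chords do not change. Call an arc $\alpha$ of $\Gamma$ {\it descending} if it has the second or third pattern. In that case let $\Gamma^\alpha<\Gamma$ be the least diagram in its triangle.

If the letters at $j$ and $j+1$ are \texttt{))} and $j+2\le 2n$, then the chords at $j,j+1,j+2$ form a descending arc, which we call $\alpha_j$. A word with no such $j$ has the form
$$(\wo\wc)^a\ \wo\,(\wo\wc)^b\,\wc .$$
Here $a$ and $b$ are determined by the type. So the least diagram $\Gamma_0$ of each type is the only one without a descending arc. In particular $\cG_{p,q}$ is connected.

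Let $\overline{\cG}$ be the quotient of $\cG_{p,q}$ in which all triangles are trivial. By Lemma~\ref{central.lem}, it suffices to show that all loops in $\overline\cG$ are trivial. We prove by induction on $\Gamma$ that all loops through diagrams $\le\Gamma$ are trivial.

For $\Delta<\Gamma$, let $w_\Delta$ be the unique class of paths from $\Delta$ to $\Gamma_0$ through diagrams smaller than $\Gamma$. For a descending arc $\alpha$ of $\Gamma$, let $w^\alpha$ be the edge between $\Gamma$ and $\Gamma^\alpha$, traversed away from $\Gamma$ and followed by $w_{\Gamma^\alpha}$. Every edge between $\Gamma$ and a smaller diagram $\Delta$ lies in the triangle of a descending arc $\alpha$. That triangle is trivial, so this edge followed by $w_\Delta$ equals $w^\alpha$. It therefore remains to show that $w^\alpha$ does not depend on $\alpha$.

{\bf Step 1: adjacent arcs.} Let $\alpha$ and $\beta$ be adjacent descending arcs. In their subsystem, both $\Gamma^\alpha$ and $\Gamma^\beta$ descend to the least diagram. So they are joined within the subsystem by a path through diagrams smaller than $\Gamma$. Every loop in the subsystem is trivial in $\overline\cG$ by Lemma~\ref{strip.lem}. Hence $w^\alpha=w^\beta$.

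{\bf Step 2: reduction to the arcs $\alpha_j$.} Nesting of parentheses makes the chords into a rooted ordered forest. A descending arc consists of a chord $b$, a child of $b$, and either the parent or a later sibling of $b$. Replace the child by the last child of $b$. Then replace the third chord by the next sibling of $b$, if there is one. Each change passes to an adjacent descending arc, and the final arc is some $\alpha_j$.

{\bf Step 3: comparison of $\alpha=\alpha_j$ and $\beta=\alpha_k$ with $j<k$.} If $k=j+1$, the arcs are adjacent, and Step 1 applies. Suppose $k\ge j+2$. Let $I$ be the interval which starts where the chord closing at $j+1$ opens, and ends at $j+2$. Only the chord at $j+2$ leaves $I$. Thus $\Gamma=\Gamma_1\natural\Gamma_2$, where $\alpha$ is an arc of $\Gamma_1$ and $\beta$ is an arc of $\Gamma_2$.

At most one of the six endpoints of $\beta$ lies in $I$, and passing to $\Gamma^\alpha$ can only move it within $I$. So $\beta$ has the same pattern in $\Gamma^\alpha$ as in $\Gamma$, and
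$$(\Gamma^\alpha)^\beta<\Gamma^\alpha<\Gamma .$$
The square with corners $\Gamma$, $\Gamma^\alpha$, $(\Gamma^\alpha)^\beta$ and $\Gamma^\beta$ commutes by Lemma~\ref{square.lem}. Its last three corners are smaller than $\Gamma$. Hence $w^\alpha=w^\beta$.
\end{proof}

\section{Spaces of Spanning Discs}\label{discs.sec}

From now on $(M,\xi)$ is tight. Fix the classical invariants of $m$ unknots, and let $(p_i,q_i)$ be the corresponding types. Let $\cD$ be the space of systems of $m$ disjoint admissible discs whose boundaries have these invariants. A contact embedding $\Phi$ of a slab in $M$ determines a path of admissible discs,
$$\varphi_s(y,t)=\Phi(y,t+s),\qquad a\le s\le b,$$
which we call its {\it sweep}. The same applies to $m$ disjoint slabs.

\begin{lem}\label{discretize.lem}
Every path in $\cD$ between standard systems is homotopic, relative to its endpoints, to a concatenation of paths of standard systems, sweeps of tight slabs, and reverses of such sweeps.
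\end{lem}

\begin{proof}
Let $\varphi_s$ be the path. Its germ along the boundary extends to an ambient contact isotopy $\psi_s$ with $\psi_0=\mathrm{id}$. The path is homotopic to $\psi_s^{-1}\varphi_s$ followed by $\psi_s\psi_1^{-1}\varphi_1$. The second path consists of standard systems. So we may assume that $\varphi_s$ is constant near the boundary.

Fix $s_0$ and a small $\epsilon>0$. For $s$ near $s_0$, the discs $\varphi_s$ are $C^1$-close to $\varphi_{s_0}$. Isotopy extension then gives a family of embeddings $\Phi_s$ of $m$ copies of $D\times[0,\epsilon]$, equal to $\varphi_s$ near the bottom and to $\varphi_{s_0}$ near the top and the side. On a short interval $[s',s'']$ around $s_0$, the path is therefore homotopic to the sweep up $\Phi_{s'}$ followed by the sweep down $\Phi_{s''}$.

By compactness, the whole path is homotopic to a finite zigzag of such sweeps. Apply (C1) at each turning point, and compose the two adjacent embeddings with the resulting isotopy. Every embedding now pulls $\xi$ back to a union of slabs. These are tight because $M$ is.
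\end{proof}

\begin{prop}\label{kernel.prop}
The space $\cD$ is connected. The kernel of $\ev_*:\pi_1(\cD)\to\pi_1(S\xi)^m$ is generated by commuting elements $z_i$, one for each mixed component. The loop $z_i$ consists of the three sweeps of a triangle on the $i$-th disc, joined by paths of standard systems, while the other discs stay standard with fixed diagrams.
\end{prop}

\begin{proof}
Let $\widetilde\cD\to\cD$ be the pullback under $\ev$ of the universal cover of $(S\xi)^m$. By Lemma~\ref{ball.lem}, the points of $\widetilde\cD$ lying over standard systems with given diagrams form a connected, simply connected space. In the fundamental groupoid of $\widetilde\cD$, we may therefore identify each of these spaces with a single object.

Consider a tight slab from $\Gamma$ to $\Gamma'$ on the $i$-th disc, with fixed diagrams on the other discs. Embed it, together with those discs, in $M$, and lift its sweep to $\widetilde\cD$. By Lemma~\ref{ball.lem}, such lifted embeddings exist and form a connected space. So the sweep defines a morphism which is independent of the embedding and the lift. Lengthening the slab only adds a path of standard systems. An isotopy of the slab relative to its boundary gives a homotopy of sweeps. Thus, by (C2), the morphism depends only on the diagrams.

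If a stack of slabs is tight, its morphism is the product of the morphisms of the slabs, as one sees by embedding the whole stack. By (C4), the relations of $\cG_{p_i,q_i}$ therefore hold among these morphisms. Morphisms on different discs commute, since we can embed both slabs at once and sweep them independently. We obtain a functor from $\prod_i\cG_{p_i,q_i}$ to the fundamental groupoid of $\widetilde\cD$.

By (C1), every system can be joined to a standard one. By Lemma~\ref{discretize.lem} and (C3), every path between standard systems is in the image of the functor. Proposition~\ref{cyclic.prop} now shows that $\widetilde\cD$ is connected and that $\pi_1(\widetilde\cD)=\ker\ev_*$ has the stated generators.
\end{proof}

\section{A Hopf Invariant of Loops}\label{invariant.sec}

\begin{defn}
Let $\varphi_s$ be a loop in $\cD$. Along the $i$-th disc, the co-oriented plane fields $\varphi_s^*\xi$ form a loop of maps $D\to S^2$ which are fixed on $\partial D$. Its homotopy class is an element
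$$h_i(\varphi)\in\pi_1(\Omega^2S^2)=\pi_3(S^2)=\Z .$$
\end{defn}

\begin{prop}\label{iso.prop}
If $k$ of the components are mixed, then $\ev_*$ and the invariants $h_i$ of the mixed components define an isomorphism
$$\pi_1(\cD)\longrightarrow\pi_1(S\xi)^m\times\Z^k .$$
\end{prop}

\begin{proof}
The pulled-back plane fields are constant along a path of standard systems. Along a sweep, they trace out the plane field of the slab. Hence $h_j(z_i)=0$ for $j\ne i$, and $h_i(z_i)=\pm1$ by (C5). Injectivity follows from Proposition~\ref{kernel.prop}. By Lemma~\ref{ball.lem}, loops of standard systems realize every value of $\ev_*$, with all $h_i=0$. This gives surjectivity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
Let $(\gamma_u,F_{u,\tau})$, $u\in B^2$, be a formal null-homotopy of a loop in $\Leg(M)$ based at $L$. Choose a metric on $M$, and let $\nu$ be the positive unit normal of $\xi$. The vectors $F_{u,1}$ and $\nu$ determine an orthonormal frame along $\gamma_u$. Transport this frame backwards along the homotopy $F_{u,\tau}$. We obtain a normal framing $\nu_u$ of $\gamma_u$, together with a homotopy of frames from $(\gamma_u',\nu_u)$ to $(F_{u,1},\nu)$. For $u\in\partial B^2$, this homotopy is constant and $\nu_u=\nu$.

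Choose a system of admissible discs bounded by $L$. Since $B^2$ is contractible, isotopy extension for framed links carries it to a family of disjoint spanning discs $\varphi_u$ for $\gamma_u$, such that $d\varphi_u$ takes $\ker\alpha_n$ to $\nu_u^\perp$ along each boundary. For $u\in\partial B^2$, the structures $\varphi_u^*\xi$ and $\ker\alpha_n$ agree along $\partial D$. The Legendrian neighborhood theorem with parameters makes these discs admissible, by a deformation which fixes their boundaries and the plane fields along them. So our loop lifts to a loop $\varphi$ in $\cD$.

The directions of $F_{u,1}$ at $\theta=0$ contract the loop $\ev(\varphi)$. The plane fields $\varphi_u^*\xi$ are defined along $D$ for all $u\in B^2$. The homotopy of frames deforms them along $\partial D$ to $\ker\alpha_n$, and this deformation is constant for $u\in\partial B^2$. Inserting it in a collar of $\partial D$ gives a null-homotopy of the loop which defines $h_i(\varphi)$. So all $h_i(\varphi)$ vanish.

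By Proposition~\ref{iso.prop}, $\varphi$ is contractible in $\cD$. The boundaries of the discs in a null-homotopy contract the original loop in $\Leg(M)$.
\end{proof}

\section{Examples}\label{examples.sec}

We now prove Theorem~\ref{groups.thm}. We use two consequences of Hatcher's proof of the Smale conjecture \cite{Ha}. The spanning discs of an unknot in $S^3$ with a prescribed collar form a contractible space. So do the spanning discs of an unknot in $\R^3$ with no condition on the collar.

\begin{ex}\label{sphere.ex}{\bf Unknots in $S^3$}

Take $m=1$. The contact germs extending a given parametrized Legendrian knot form a contractible space, and so do the spanning discs extending a given germ. Hence the boundary map from $\cD$ to the component of $L$ in $\Leg(S^3)$ is a weak equivalence. Since $S\xi=S^3\times S^1$, Proposition~\ref{iso.prop} proves Theorem~\ref{groups.thm}(1).

A loop is thus classified by the winding number $\rho$ of its tangent vector in $\xi$ at $\theta=0$ and, if $L$ is mixed, by its Hopf invariant $h$.
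\end{ex}

\begin{ex}\label{unlink.ex}{\bf Unlinks in $\R^3$}

By Goldsmith's theorem \cite{Go}, in the form given in \cite{BH}, the space of ordered, oriented, unparametrized smooth unlinks in $\R^3$ has fundamental group $P\Sigma_m$. This group is generated by loops which shrink one component and pass it through another.

A loop in $\Leg(\R^3)$ based at $L$ therefore has a class $d\in P\Sigma_m$. Viewing $\R^3$ as the complement of a point in $S^3$, each component also has the invariant $\rho_i$ of Example~\ref{sphere.ex}, and each mixed component has the invariant $h_i$. Finally, the loop of the $i$-th component extends to a loop of spanning discs in $\R^3$, uniquely up to homotopy. Let $w_i$ be the winding number of the inward normal of this disc, relative to the contact framing, at $\theta=0$. We claim that
$$\Theta=(d,\rho_i,w_i,h_i):\pi_1(\Leg(\R^3),L)\longrightarrow P\Sigma_m\times\Z^{2m+k}$$
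is an isomorphism.

Suppose $\Theta$ vanishes on a loop. Since $d$ is trivial, the loop is smoothly homotopic to a loop of reparametrizations. So it extends to a loop of disjoint spanning discs. Since all $w_i$ vanish, we can turn the collars of these discs, and apply the neighborhood theorem, to make them admissible. Proposition~\ref{iso.prop} then shows that the loop is contractible.

For surjectivity, the connectedness of $\cD$ lets us assume that the components lie in disjoint Darboux balls. Shrinking one ball and moving it through another component by a contact isotopy realizes the generators of $P\Sigma_m$. Loops supported in a single ball have trivial $d$, and affect the invariants of only that component. By Proposition~\ref{iso.prop}, applied inside the ball, loops of admissible discs realize all values of $\rho_i$ and, for a mixed component, of $h_i$. They have $w_i=0$.

It remains to realize $w_i=\pm1$. Spin the collar of an admissible disc once around its fixed boundary, inside the ball. The result is another admissible disc with the same germ along the boundary. Join it back to the original disc through admissible discs in the ball, using Proposition~\ref{kernel.prop}. The boundaries form a loop with $w_i=\pm1$. This proves Theorem~\ref{groups.thm}(2).
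\end{ex}

\subsection*{Transverse Case}

\begin{proof}[Proof of Corollary~\ref{transverse.cor}]
Let $(\gamma_u,F_{u,\tau})$, $u\in B^2$, be a formal null-homotopy of a loop of transverse unlinks. Trivialize $\xi$ along the links $\gamma_u$, continuously in $u$. For $u\in\partial B^2$, the transverse neighborhood theorem gives contact embeddings $\varphi_u$ of a fixed union $N$ of thin standard solid tori, with cores $\gamma_u$ and with this trivialization.

Transport the trivialization backwards along $F_{u,\tau}$ to frame every $\gamma_u$. Then $\varphi_u$ extends to a family of smooth embeddings over $B^2$. The homotopy of frames deforms $d\varphi_u$ to a bundle isomorphism taking the contact planes of $N$ to $\xi$. This deformation is defined first along the cores, and then on $N$ by retracting to the cores. It is constant for $u\in\partial B^2$.

Choose a Legendrian link $\Lambda\subset N$ whose positive transverse push-off is transversely isotopic in $N$ to the cores. The family $\varphi_u(\Lambda)$, with the deformation of $d\varphi_u$, is a formal null-homotopy of a loop of Legendrian unlinks. By Theorem~\ref{main.thm}, that loop is contractible. Positive push-offs can be taken in compact families, so the loop of push-offs is contractible through transverse links. It is homotopic to the original loop.
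\end{proof}

\begin{thebibliography}{FMP2}

\bibitem[BH]{BH} T. Brendle and A. Hatcher, Configuration spaces of rings and wickets, {\it Comment. Math. Helv.} 88 (2013).

\bibitem[Co]{Co} V. Colin, Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues, {\it C. R. Acad. Sci. Paris} 324 (1997).

\bibitem[CN]{CN} G. Corrigan and I. Nonino, Motion groups, Legendrian links, and non-trivial loops of embeddings, arXiv:2610.10804.

\bibitem[E1]{E1} Y. Eliashberg, Contact 3-manifolds twenty years since J. Martinet's work, {\it Ann. Inst. Fourier} 42 (1992).

\bibitem[E2]{E2} Y. Eliashberg, Classification of contact structures on $\R^3$, {\it Internat. Math. Res. Notices} (1993).

\bibitem[EF]{EF} Y. Eliashberg and M. Fraser, Topologically trivial Legendrian knots, {\it J. Symplectic Geom.} 7 (2009).

\bibitem[FMP1]{FMP1} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas, Fundamental groups of formal Legendrian and horizontal embedding spaces, {\it Algebr. Geom. Topol.} 20 (2020).

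\bibitem[FMP2]{FMP2} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas, The homotopy type of the contactomorphism groups of tight contact 3-manifolds, part I, preprint (2020).

\bibitem[FM]{FM} E. Fern\'andez and H. Min, Cabling families of Legendrian embeddings, preprint (2023).

\bibitem[Ge]{Ge} H. Geiges, {\it An Introduction to Contact Topology}, Cambridge University Press, 2008.

\bibitem[G1]{G1} E. Giroux, Convexit\'e en topologie de contact, {\it Comment. Math. Helv.} 66 (1991).

\bibitem[G2]{G2} E. Giroux, Structures de contact en dimension trois et bifurcations des feuilletages de surfaces, {\it Invent. Math.} 141 (2000).

\bibitem[Go]{Go} D. Goldsmith, The theory of motion groups, {\it Michigan Math. J.} 28 (1981).

\bibitem[Ha]{Ha} A. Hatcher, A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$, {\it Ann. of Math.} 117 (1983).

\bibitem[H1]{H1} K. Honda, On the classification of tight contact structures I, {\it Geom. Topol.} 4 (2000).

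\bibitem[H2]{H2} K. Honda, Gluing tight contact structures, {\it Duke Math. J.} 115 (2002).

\bibitem[HT]{HT} K. Honda and Y. Tian, Contact categories of disks, {\it J. Symplectic Geom.} 20 (2022).

\bibitem[Hu]{Hu} Y. Huang, Bypass attachments and homotopy classes of 2-plane fields in contact topology, {\it J. Symplectic Geom.} 12 (2014).

\bibitem[Ka]{Ka} T. K\'alm\'an, Contact homology and one parameter families of Legendrian knots, {\it Geom. Topol.} 9 (2005).

\bibitem[MA]{MA} J. Mart\'inez-Aguinaga, Families of knots that cannot be made Legendrian parametrically, arXiv:2609.18492.

\bibitem[Ma]{Ma} D. Mathews, Chord diagrams, contact-topological quantum field theory and contact categories, {\it Algebr. Geom. Topol.} 10 (2010).

\end{thebibliography}
\end{document}
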